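# Beating factor 2 for k-MST, and a (3/2+ε)-approximation for prize-collecting Steiner tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $(12/7+\varepsilon)$-approximation for $k$-MST and quota Steiner tree, improving Garg's factor 2 from 2005. The main ingredient is a Lagrangian multiplier preserving $(3/2+\varepsilon)$-approximation for prize-collecting Steiner tree. The best previous factor for that problem was 1.7994, and the best multiplier preserving factor was 2. The analysis uses the two-witness harmonic potential of Traub and Zenklusen's algorithm for weighted tree augmentation.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with nonnegative edge lengths $d$ and a root $r$. A tree is *rooted* if it contains $r$. Unrooted problems are solved by trying every root.

- In **prize-collecting Steiner tree** (PCST), vertices have prizes $\pi\ge0$. We seek a rooted tree $T$ minimizing $d(T)+\pi(V\setminus T)$.
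- In **quota Steiner tree**, vertices have weights $\omega\ge0$. We seek a shortest rooted tree of weight at least $W$.
- **$k$-MST** is the case $\omega\equiv1$, $W=k$.

A $\beta$-approximation for PCST is *Lagrangian multiplier preserving* (LMP) if it guarantees $d(T)+\beta\pi(V\setminus T)\le\beta\cdot\mathrm{OPT}$.

**Previous results.** Goemans and Williamson [GW] gave an LMP 2-approximation for PCST. Without the LMP property, the factor was improved to 1.9672 by Archer, Bateni, Hajiaghayi and Karloff [ABHK], and then to 1.7994 by Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [AGHJM]. For $k$-MST, Arora and Karakostas [AK] obtained $2+\varepsilon$ and Garg [Ga] obtained 2. See [JMP] for the extension to quotas. To our knowledge these bounds have not been improved, and recent work [LZ, ZX] still quotes them.

**New results.**

**Theorem 1.** For every fixed $\varepsilon>0$, a randomized polynomial-time algorithm finds, with high probability, a rooted tree $T$ such that
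$$d(T)+\pi(V\setminus T)\le(\tfrac32+\varepsilon)\,d(T^*)+\pi(V\setminus T^*)\quad\text{for every rooted tree }T^*.$$

Running this algorithm with prizes $(\frac32+\varepsilon)\pi$ gives an LMP $(\frac32+\varepsilon)$-approximation.

**Theorem 2.** For every fixed $\varepsilon>0$, a randomized polynomial-time algorithm finds, with high probability, a $(\frac{12}7+\varepsilon)$-approximate solution to quota Steiner tree, and hence to $k$-MST.

**Method.** Traub and Zenklusen [TZ] represent each link of a solution by at most two simple *witnesses*. A link of cost $c$ has potential $\frac32c$, $c$ or $0$ when two, one or none of its witnesses remain. This rewards partial progress towards deleting it. The idea builds on the witness sets of [BGRS] and the harmonic potential of [GORZ].

We take the witnesses of a tree edge to be its two traversals in an Euler tour. The witnesses then form paths. On a path, costs can be shared so that no vertex is charged more than its prize, which is what the LMP property requires. We put the potential on the reference solution and use it to analyze iterative randomized rounding, the counterpart of local search discussed in [TZ, Section 4].

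This argument (Section 3) handles forests in which each tree pays an opening cost. Sections 4 and 5 reduce PCST to that case, one length scale at a time.

Theorem 2 needs a further step. Black-box Lagrangian relaxation for partial covering loses a factor $4/3$ [Me], which here would give 2 again. Section 6 uses witnesses a second time and loses only $8/7$.

## 2. Preliminaries

We work in the metric closure. An *instance* $I=(V,d,\pi,r)$ is a finite pseudometric space with prizes and a root. A *terminal* is a point $v\ne r$ with $\pi_v>0$. Put
$$\mathrm{val}_\alpha(T)=\pi(T)-\alpha\, d(T),$$
and let $\mathrm{opt}_\alpha(I)$ be its maximum over rooted trees.

Let $\mathrm{st}(X)$ be the minimum length of a tree containing $X$. It is computable in polynomial time when $|X|$ is bounded [DW]. Doubling a tree shows that
$$\mathrm{st}(X)\ge(|X|-1)\,t/2\quad\text{if the points of $X$ are pairwise at distance at least }t.\tag{1}$$

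### Reductions

An instance $I'$ is a *reduction* of $I$ if every rooted tree of $I'$ can be efficiently turned into a rooted tree of $I$ without decreasing $\mathrm{val}_1$. Lowering prizes and raising distances give reductions. So do the following two operations.

**Contraction.** Take disjoint sets $Q$, each contained in a known connected subgraph of length at most $c_Q\le\pi(Q)$. Identify each $Q$ to one point of prize $\pi(Q)-c_Q$, and take shortest-path distances. To convert a tree back, expand its edges into shortest paths and add the subgraph of every contracted set that is met.

**Absorption.** This operation turns part of the prizes into discounts on distances. Fix a constant $\kappa$ and write $\pi=\pi'+u$ with $\pi',u\ge0$. For $a,b\in K\subseteq V$ with $|K|\le\kappa+2$, define
$$D_K(a,b)=\max_X\ \min_Y\ \big[\mathrm{st}(Y)-u(Y\setminus X)\big].$$
Here $X$ ranges over subsets of $K$ containing $a$ or $b$, and $Y$ ranges over subsets of $K$ with $Y\cap X\neq\emptyset$ and $a,b\in X\cup Y$. The set $X$ represents points that are already connected, whose prizes cannot be collected again.

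Taking $X=K$ shows $D_K\ge0$. Let $d'$ be the shortest-path pseudometric of the lengths $\min_K D_K(a,b)$. Taking $K=\{a,b\}$ shows $d'\le d$.

**Lemma 1.** $(V,d',\pi',r)$ is a reduction of $(V,d,\pi,r)$.

*Proof.* Given $T'$, expand its edges into shortest paths and take a spanning tree of their union. Process its edges $ab$ from the root outwards, growing a connected subgraph from $r$.

For an edge $ab$, let $K$ attain its length and let $X$ be the part of $K$ already connected. Add a shortest tree on the best $Y$. The sets $Y\setminus X$ of different steps are disjoint. So the resulting tree $T$ contains all points of $T'$ and satisfies $d(T)-u(T)\le d'(T')$. ∎

### Reference trees

A rooted tree is *binary* if each node has at most two children. A *reference tree* is a binary tree with edge lengths $\ell$ and a map from its nodes to $V$. The root maps to $r$, and each edge is at least as long as the distance between the images of its ends. Any rooted tree becomes a reference tree if we copy nodes and join the copies by edges of length zero.

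*Shares* on a reference tree are numbers $w_x\ge0$. Nodes with $w_x>0$ are called *share nodes* and must map to terminals. The shares mapped to a terminal $v$ must sum to at most $\pi_v$.

**Lemma 2.** Let a binary tree have nonnegative weights on its nodes and edges, with total $M$, and let $\theta>0$. One can delete at most $M/\theta$ edges so that each remaining component, excluding its top node, has weight less than $2\theta$.

*Proof.* Call a non-root node heavy if its current subtree and its parent edge together weigh at least $\theta$. Repeatedly take a deepest heavy node, delete its parent edge, and set its subtree aside. Each step removes weight at least $\theta$. No child of the top node of a resulting component is heavy. ∎

## 3. Rounding with two witnesses per edge

The procedure **Round** takes an opening cost $\lambda>0$ and a constant $\kappa$. It builds disjoint *clusters* and fixes a *price* $p_v\in[0,\pi_v]$ for each terminal. Initially the only cluster is $\{r\}$. Points in clusters are called *covered*.

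Let $U$ be the set of uncovered terminals. For nonempty $K\subseteq U$ with $|K|\le\kappa$, put
$$\gamma(K)=\min\Big\{\lambda+\mathrm{st}(K),\ \min_{a\text{ covered}}\mathrm{st}(K\cup\{a\})\Big\}.$$
Each iteration solves the linear program
$$\min\Big\{\sum_K\gamma(K)\xi_K+\sum_{v\in U}\pi_vz_v\ :\ \sum_{K\ni v}\xi_K+z_v=1\ \ (v\in U),\quad \xi,z\ge0\Big\}$$
and its dual
$$\max\{p(U)\ :\ p(K)\le\gamma(K)\text{ for all }K,\quad p\le\pi\}.$$
Since $\gamma$ is monotone, replacing negative entries of $p$ by zero preserves feasibility. So an optimal $p$ is nonnegative.

- If $\xi=0$, then $p=\pi$ on $U$. Fix these prices and stop.
- Otherwise sample $K$ with probability $\xi_K/\|\xi\|_1$, fix the current prices on $K$, and buy the tree attaining $\gamma(K)$. If the first term attains the minimum, $K$ becomes a new cluster. Otherwise $K$ joins the cluster of $a$.

By complementary slackness, $p(K)=\gamma(K)$ for the sampled set. Let $c_Q$ be the length bought for a final cluster $Q$. Then
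$$\pi(Q)-c_Q=\lambda+\sum_{v\in Q}(\pi_v-p_v).\tag{2}$$
For the root cluster, (2) holds without the term $\lambda$, where $p_r=0$.

For a share node $x$ mapped to $v$, write $\hat p_x=w_xp_v/\pi_v$. For other nodes put $\hat p_x=0$.

**Lemma 3.** Let $Z$ be a fixed subtree of a reference tree, containing at most $\kappa$ share nodes. The final prices satisfy
$$\mathbb E[\hat p(Z)]\le\tfrac32\ell(Z)+\lambda .$$
The term $\lambda$ can be omitted if $Z$ contains the root.

*Proof.* If $Z$ contains the root, call it $o$. Otherwise attach a new node $o$ by an edge of length $\lambda$. Fix a walk from $o$ that visits every node, uses each edge at most twice, and uses the new edge once. View the walk as a path of *positions* joined by *steps*. Assign each share node to one of its positions.

**The potential.** A share node is *live* if its terminal is uncovered. A position is an *anchor* if it is the first position, or if it is assigned to a share node that is no longer live.

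A *configuration* is a set of steps in which every maximal run of consecutive steps starts at an anchor. A live node is *served* if the step entering its position is in the configuration, and *abandoned* otherwise. Let $m_e\in\{0,1,2\}$ count the chosen steps on edge $e$. The potential of the configuration is
$$\sum_eH_{m_e}\ell_e+w(\text{abandoned nodes}),\qquad H_0=0,\quad H_1=1,\quad H_2=\tfrac32 .$$
Let $\Psi$ be the minimum potential of a configuration. Choosing all steps shows that $\Psi$ is initially at most the claimed bound.

Consider one iteration and a minimizing configuration. Give each chosen step on $e$ the weight $\ell_e/m_e$. As in [TZ], deleting any set of steps lowers $\sum_e H_{m_e}\ell_e$ by at least their total weight.

**Charges.** Scan each run from its start and cut it into nonempty *groups* of steps. A group ends as soon as the total share of the live nodes it enters is at least its total weight. No unfinished group remains at the end of a run, since deleting it would lower the potential.

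Within a group, charge $\tau_x=w_x$ to each live node entered before the last position. Charge the rest of the group's weight to the last position. By the stopping rule, this rest is nonnegative and at most the live share at that position. Charge $\tau_x=w_x$ to each abandoned node. Then $0\le\tau_x\le w_x$, and
$$\sum_{x\text{ live}}\hat p_x\ \le\ \sum_{e:\,m_e>0}\ell_e+w(\text{abandoned})\ =\ \sum_{x\text{ live}}\tau_x\ \le\ \Psi,\tag{3}$$
where $\hat p$ refers to the current dual solution.

To see the first inequality, take a component of the edges with $m_e>0$ that contains served nodes. It also contains the node at some anchor. If $K$ is the set of terminals of its served nodes, its length is therefore at least $\gamma(K)\ge p(K)$. This is at least the sum of $\hat p_x$ over those nodes.

**Progress.** We claim that if a set $Y$ of live nodes becomes covered, then $\Psi$ falls by at least $\tau(Y)$.

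In each group that enters a node of $Y$, delete all steps up to the last such node. What remains is a configuration, because the positions of $Y$ are now anchors. By the stopping rule, the deleted weight is at least the total charge of the nodes entered by deleted steps.

Among these nodes, those outside $Y$ become abandoned. None of them is last in its group, so each adds exactly $w_x=\tau_x$ back to the potential. Finally, each previously abandoned node of $Y$ lowers the potential by $w_x=\tau_x$. This proves the claim.

**Comparison.** For a live node $x$ mapped to $v$, put $y_x=1-z_v$. It becomes covered with probability $y_x/\|\xi\|_1$. If $y_x<1$, complementary slackness gives $\hat p_x=w_x\ge\tau_x$. Hence $(1-y_x)\tau_x\le(1-y_x)\hat p_x$ for every live $x$. Together with (3), this gives
$$\sum_{x\text{ live}} y_x\tau_x\ \ge\ \sum_{x\text{ live}} y_x\hat p_x .$$
So the expected price fixed on $Z$ in this iteration is at most the expected decrease of $\Psi$. In the last iteration, (3) bounds all remaining prices by $\Psi$. Summing over the iterations proves the lemma. ∎

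## 4. One phase

Fix an integer $h\ge10$ and put
$$\alpha=\tfrac32+\tfrac5h\le2,\qquad \eta=\frac1{1000h^3}.$$
Choose an integer $J\ge2$ with $(1+\eta)^{2-J}\le\eta^2/5$, and put $\kappa=2^{J+2}$. For a scale $\mu>0$, put
$$s=\mu/2^J,\qquad\rho=h\mu,\qquad\lambda=24h^2\mu .$$

The procedure $\mathrm{Phase}(I,\mu)$ has four steps.

1. **Coarsen.** This is a simplified form of moat growing [GW]. Each terminal starts as an active singleton. As time $t$ runs from $0$ to $s$, each active set spends its members' prizes at total rate 1. Two active sets at distance at most $t$ are joined by a shortest edge and merge. A set that has spent all its prize is discarded, and its prizes are set to zero. At time $s$, contract the surviving sets. Call the result $I_1$.
2. **Round.** Run Round on $I_1$ and contract the clusters.
3. **Absorb.** Absorb the whole prize of each uncovered terminal, and $\lambda/4$ of the prize of each non-root cluster. Call the new distances $d'$.
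4. **Merge.** On the remaining terminals and the root, join all pairs at distance less than $\lambda/4$. Contract each component along a spanning tree.

In Step 1, a surviving set has spent $s$ plus the sum of its merge times. This exceeds the length of its joining edges. So its prize in $I_1$ exceeds its unspent prize.

By (2), each non-root cluster $Q$ contributes at least
$$\lambda/2+\sum_{v\in Q}(\pi^1_v-p_v)\tag{4}$$
to the final prize of the point containing it, where $\pi^1$ denotes the prizes of $I_1$. The root cluster contributes the same expression without $\lambda/2$.

Call an instance *$\sigma$-separated* if every terminal has prize at least $\sigma$, and the terminals and the root are pairwise at distance at least $\sigma$. The output of a phase is a reduction of $I$. It is $\lambda/4$-separated, hence $2\mu$-separated. The number of points and the diameter do not increase.

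**Proposition 4.** Let $I$ be $\sigma$-separated with $\sigma>0$, with at most $n$ points and diameter at most $\Delta$. Then either $\{r\}$ attains $\mathrm{opt}_\alpha(I)$, or some integer power of two $\mu\in(\sigma/2,\,4n\Delta)$ satisfies
$$\mathbb E\big[\mathrm{opt}_\alpha(\mathrm{Phase}(I,\mu))\big]\ge\mathrm{opt}_\alpha(I).$$

The rest of this section proves the proposition. The root's prize is an additive constant, so assume $\pi_r=0$. Let $T$ attain $\mathrm{opt}_\alpha(I)$ and contain a terminal. Make $T$ a reference tree, with each prize carried by one node. It remains a reference tree under contractions.

### 4.1 Choosing the scale

A *subforest* $F$ is a subgraph of $T$ containing the root. Let $N(F)$ count its non-root components, and let $T\setminus F$ be the set of nodes it omits. Define the nondecreasing function
$$M(t)=\min_F\ \big[\ell(F)+\pi(T\setminus F)+tN(F)\big].$$
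By (1), for $t\le\sigma/2$ it equals $t$ times the number of terminals in $T$. It is constant for $t\ge n\Delta$.

Let $\mu$ be the smallest power of two with $M(\mu)\le(1+\eta)M(\mu/2)$. Then $\sigma/2<\mu<4n\Delta$. Put
$$m=M(\mu),\qquad\Gamma=\eta m/5 .$$
We will show that the phase gains at least $m/(2h)$ and loses only $O(h^2\eta m)$.

Minimality of $\mu$ gives $M(\mu/2^j)\le(1+\eta)^{1-j}m$ for $j\ge1$. Hence
$$\sum_{j\ge0}M(s/2^j)\le\Gamma.\tag{5}$$
For $t=s/2^j$ we also have $M(2t)>M(t)$. So every subforest attaining $M(t)$ has $N(F)\ge1$.

### 4.2 The effect of coarsening

Given shares $w$, define $M_w$ like $M$, with $w$ in place of $\pi$.

**Lemma 5.** There are shares $w$ on $T$, valid for $I_1$, with at most $2\Gamma/s$ share nodes, such that
$$w(T)\ge\pi(T)-3\Gamma\qquad\text{and}\qquad M-4\Gamma\le M_w\le M+\Gamma .$$

*Proof.* Let $t=s/2^j$ and let $F$ attain $M(t)$. During $(t/2,t]$, distinct active sets are more than $t/2$ apart. By (1), at any such time at most $1+4\ell(Z)/t$ of them meet a given component $Z$ of $F$. So in this interval the nodes of $T$ spend at most
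$$\pi(T\setminus F)+(N(F)+1)\,t/2+2\ell(F)\le2M(t).$$
By (5), they spend at most $2\Gamma$ in total.

Let $F_s$ attain $M(s)$. Divide depths in $T$, measured by $\ell$, into bands of width $s/2$ with a random offset. Delete the edges of $F_s$ whose ends lie in different bands. For some offset, at most $2\ell(F_s)/s$ edges are deleted. Call the resulting components *chunks*. Their number is at most
$$N(F_s)+1+2\ell(F_s)/s\le2\Gamma/s .$$

A chunk has diameter less than $s$, so it meets at most one surviving set. If it meets one, place the chunk's whole unspent prize as a share on one of its nodes in that set. All other shares are zero. These shares are valid for $I_1$. The prize not turned into shares is at most $2\Gamma+\pi(T\setminus F_s)\le3\Gamma$.

Finally, take any subforest and add all chunks that it meets. This adds length at most $\Gamma$ and creates no new component. The omitted set $O$ now consists of whole chunks and nodes outside $F_s$, so $\pi(O)-3\Gamma\le w(O)\le\pi(O)$. Both bounds on $M_w$ follow. ∎

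From now on, let $F$ attain $M_w(\mu)$ and write $N=N(F)$. Then
$$N\mu/2\le M_w(\mu)-M_w(\mu/2)\le\eta m+5\Gamma=2\eta m .$$
Apply Lemma 2 with unit weights on share nodes and $\theta=\kappa/2$. This gives an edge set $E_1$ such that each component of $T-E_1$ has at most $\kappa$ share nodes. We have
$$N\mu\le4\eta m,\qquad |E_1|\,\mu\le\Gamma,\qquad \ell(F)+w(T\setminus F)\ge m-4\Gamma-N\mu\ge m/2.\tag{6}$$

None of $w,F,E_1$ depends on the random choices in Round. Applying Lemma 3 to each component of $F-E_1$ gives
$$\mathbb E[\hat p(F)]\le\tfrac32\ell(F)+\lambda(N+|E_1|).\tag{7}$$

It remains to show that, after Step 3, the clusters met by $F$ can be connected while saving almost all of $\ell(F)$.

### 4.3 Two connection lemmas

Fix an outcome of Round. For nodes of $T$, we write $d'$ for the distance between their images after Step 3.

Let $x_0,\dots,x_j$ be a path in $T$. For $0<i<j$, let the *bead* $B_i$ consist of $x_i$ and possibly a subtree hanging from $x_i$ off the path. Fix $\beta\in[0,1]$. For an interval $0\le i<i'\le j$, define
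$$g(i,i')=\ell(x_i,\dots,x_{i'})+\sum_{i<t<i'}\big(\ell(B_t)-\beta w(B_t)\big).$$

**Lemma 6.** Suppose each bead has length at most $\rho$, and the beads together contain at most $\kappa$ share nodes. Suppose also that, for every $q\ge1$, the sum of $g$ over any $q$ edge-disjoint intervals is at most $g_0+q\rho$. Then $d'(x_0,x_j)\le g_0+6\rho$.

*Proof.* Let $K$ consist of the images, after Step 2, of $x_0$, $x_j$ and the share nodes of the beads. We bound $D_K$. Let $X\subseteq K$ be given. By symmetry, assume it contains the image of $x_0$.

Call a point of $K$ *special* if it lies in $X$ or is a contracted cluster. A bead *touches* the images of its share nodes. We also let $B_0=\{x_0\}$ touch the image of $x_0$. Start with $i'=j$ and repeat the following.

- Let $i<i'$ be largest such that $B_i$ touches a special point $z$. Buy the path from $x_i$ to $x_{i'}$, the beads strictly between them, and the path in $B_i$ from $x_i$ to $z$.
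- If $z\in X$, stop. Otherwise let $B_{i'}$ now be the first bead touching $z$, and buy the path in it from $z$ to $x_{i'}$.

The bought edges connect the image of $x_j$ to $X$. Suppose $q$ intervals are used. Share nodes strictly inside them map to uncovered terminals outside $X$, whose prizes were fully absorbed. The construction also visits $q-1$ distinct clusters outside $X$, of which at most one is the root cluster.

So the bought length minus the absorbed prize collected outside $X$ is at most
$$(g_0+q\rho)+2q\rho-\max\{q-2,0\}\,\lambda/4\ \le\ g_0+6\rho ,$$
because $\lambda/4\ge3\rho$. ∎

The next lemma uses the shifting argument of Borchers and Du [BD].

**Lemma 7.** Let a binary tree have edge weights in $[0,c]$, with total $C$. Suppose some nodes are colored, using at most $q+1$ colors. Suppose the root and all nodes with fewer than two children are colored. Then some edge set of weight at most $C/h+hcq$ connects all colors, once nodes of equal color are identified.

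*Proof.* From each uncolored node, go to its left child and then follow right children until a colored node is reached. These paths are edge-disjoint. So for some residue modulo $h$, the paths starting at levels with that residue weigh at most $C/h$. Buy them, and give each starting node the color at the end of its path.

Every non-root colored node now reaches a colored proper ancestor within $h$ edges. These upward paths connect all colors, and at most $q$ of them suffice. ∎

### 4.4 Rebuilding the reference tree

Let $T^\circ$ be the smallest subtree of $T$ containing $F$ and $E_1$. Call its edges outside $F$ *outer edges*. Let $A_0$ consist of the root, the ends of the edges in $E_1$, and the nodes of $F$ incident with an outer edge.

Contract the $N+1$ components of $F$ in $T^\circ$. At most $|E_1|$ other nodes are leaves, so the contracted components have total degree at most $2N+|E_1|$. Hence
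$$a:=|A_0|-1\le2N+3|E_1|.\tag{8}$$
Every outer edge has a node of $A_0$ below it. Indeed, below it lies an end of an $E_1$-edge or a node of $F$. In the latter case, the first node of $F$ on the way down is in $A_0$.

Let $A$ be $A_0$ together with all share nodes of $F$ whose terminals were covered. Let $S\subseteq T^\circ$ be the subtree spanned by $A$. It contains all outer edges. Split $S$ into paths, called *segments*, at the nodes of $A$ and at the nodes with two children in $S$.

By the definition of $A_0$, each segment is of one of two kinds:

- *inner*, with all its edges in $F$;
- *outer*, with no edge and no interior node in $F$.

The interior nodes of a segment and the subtrees hanging from them lie in one component of $T-E_1$. So they contain at most $\kappa$ share nodes.

**Outer segments.** Optimality of $F$ gives
$$w(Y)\le\ell(Y)+\mu\quad\text{for every subtree $Y$ disjoint from }F.\tag{9}$$
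For an outer segment $e$, let $Y_e$ consist of its edges, its interior nodes, and all subtrees hanging from these nodes. It contains no node of $F$.

We apply Lemma 6 with $\beta=3/4$. Include a hanging subtree $P$, counted with its attaching edge, in its bead exactly when $\frac34w(P)>\ell(P)$. By (9), such a subtree has $\ell(P)<3\mu\le\rho$. This choice ensures $g(0,j)\le\ell(Y_e)-\frac34w(Y_e)$.

Removing $q$ intervals leaves at most $q+1$ stretches. By (9), each contributes at least $-\mu$ to $g(0,j)$. So the $q$ intervals sum to at most $g(0,j)+(q+1)\mu\le g(0,j)+q\rho$. The distance between the ends of $e$ therefore satisfies
$$d'(e)\le\ell(Y_e)-\tfrac34w(Y_e)+6\rho .$$

The lower end of an outer segment is either in $A_0$, or has nodes of $A_0$ in both child subtrees. So there are at most $2a$ outer segments. The nodes and edges of $T$ that lie neither in $F$ nor in any $Y_e$ form parts of two types.

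- Subtrees hanging from $F$, with their attaching edges. Each has $w\le\ell$, by optimality of $F$.
- Lower ends of outer segments that lie outside $F$, with the subtrees hanging from them off $S$. There are at most $2a$ such parts, and each satisfies (9).

It follows that
$$\sum_{e\text{ outer}}d'(e)\le\ell(T)-\ell(F)-\tfrac34w(T\setminus F)+2a(\mu+6\rho).\tag{10}$$

**Inner segments.** For an inner segment $e$, let $Y_e$ be the segment together with the subtrees of $F$ hanging from its interior nodes. These are edge-disjoint subgraphs of $F$. Call a hanging subtree *long* if its length, including the attaching edge, exceeds $\rho$. Include the other hanging subtrees in the beads, and take $\beta=1$.

Consider an interval with $t$ long subtrees strictly inside it. Delete from $F$ the interval's path edges, its interior beads, and the attaching edges of these long subtrees. This adds $1+t$ components. Optimality of $F$ therefore gives $g(i,i')\le(1+t)\mu$.

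The segment has at most $\ell(Y_e)/\rho$ long subtrees, so Lemma 6 applies with $g_0=\ell(Y_e)/h$. Since also $d'(e)\le\ell(Y_e)$,
$$d'(e)\le\min\{\ell(Y_e),6\rho\}+\ell(Y_e)/h.\tag{11}$$

**Connecting the clusters.** Color the root and the covered share nodes of $F$ by their clusters. Suppose $q$ non-root clusters occur. Give every other node of $A_0$ its own color.

Apply Lemma 7 to the tree whose edges are the segments. Inner segments have weight $\min\{\ell(Y_e),6\rho\}$ and outer segments have weight zero. The selected weight is at most $\ell(F)/h+6h\rho(q+a)$.

Note that $6h\rho=\lambda/4$ and $2(\mu+6\rho)\le\lambda/4$. By (10) and (11), there is a rooted tree $T'$ containing these $q$ clusters with
$$d'(T')\le\ell(T)-\big(1-\tfrac2h\big)\ell(F)-\tfrac34w(T\setminus F)+\tfrac14\lambda q+\tfrac12\lambda a .$$

Uncovered share nodes have $\hat p_x=w_x$. So by (4), the image of $T'$ after Step 4 collects prize at least $\lambda q/2+w(F)-\hat p(F)$. Let $I'$ be the output of the phase. Since $\frac32\le\alpha\le2$,
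$$\mathrm{opt}_\alpha(I')\ge w(F)-\hat p(F)-\alpha\ell(T)+\big(\alpha-\tfrac4h\big)\ell(F)+\tfrac98w(T\setminus F)-\lambda a .$$

Take expectations and use (7) and (8), followed by Lemma 5 and (6):
$$
\begin{aligned}
\mathbb E[\mathrm{opt}_\alpha(I')]
&\ge w(T)-\alpha\ell(T)+\frac{\ell(F)+w(T\setminus F)}h-\lambda(3N+4|E_1|)\\
&\ge \mathrm{opt}_\alpha(I)-3\Gamma+\frac m{2h}-24h^2(12\eta m+4\Gamma)\\
&\ge \mathrm{opt}_\alpha(I)+\frac m{2h}-310h^2\eta m\\
&\ge\mathrm{opt}_\alpha(I).
\end{aligned}
$$
This proves Proposition 4. ∎

## 5. Proof of Theorem 1

Let $n=|V|$ and $h\ge\max\{10,13/\varepsilon\}$. Let $T^*$ minimize the right-hand side of Theorem 1. If $d(T^*)=0$, the tree on all points at distance zero from $r$ suffices.

Otherwise, try all values $L=2^id(a,b)>0$ with $a,b\in V$ and $0\le i\le\lceil\log_2n\rceil$. One of them satisfies $d(T^*)\le L\le2d(T^*)$. Keep only the set $V'$ of points within distance $L$ of $r$.

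Put $\sigma_0=L/(hn)$. Add $\sigma_0$ to all distances between distinct points, and set prizes below $\sigma_0$ to zero. The resulting reduction $I_0$ is $\sigma_0$-separated and has diameter at most $3L$. It satisfies
$$\mathrm{opt}_\alpha(I_0)\ge\mathrm{val}_\alpha(T^*)-3L/h .$$

Define $\mathrm{Solve}(I,\sigma)$ as follows. For every power of two $\mu\in(\sigma/2,12nL)$, compute $\mathrm{Solve}(\mathrm{Phase}(I,\mu),2\mu)$ and convert the result back to $I$. Among these trees and $\{r\}$, return one with the largest $\mathrm{val}_1$.

By Proposition 4 and induction on the number of available scales, every $\sigma$-separated instance in the recursion satisfies
$$\mathbb E[\mathrm{val}_1(\mathrm{Solve}(I,\sigma))]\ge\mathrm{opt}_\alpha(I).$$

Scales strictly increase along each branch, and there are at most $\log_2(24n^2h)+1$ of them. So $\mathrm{Solve}(I_0,\sigma_0)$ makes $O(n^2h)$ calls. All distances and prizes remain integer multiples of one rational of polynomial bit length. Each call therefore takes polynomial time for fixed $h$.

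It remains to pass from expectation to high probability. The output $T$ satisfies
$$\mathbb E[d(T)+\pi(V'\setminus T)]\le X:=\alpha d(T^*)+\pi(V'\setminus T^*)+3L/h .$$
If $X\ge nL$, the star from $r$ to all of $V'$ already has value at most $X$. Otherwise, by Markov's inequality, a run has value at most $X+L/h$ with probability at least $1/(nh+1)$.

Repeat polynomially many times and return the best of all candidate trees. Since $\alpha d(T^*)+4L/h\le(\frac32+\frac{13}h)d(T^*)$, adding $\pi(V\setminus V')$ to both sides proves the theorem. ∎

## 6. Quotas and k-MST

We use the multiple exchange theorem for matroids [Gr, Wo]:

> If $B_1,B_2$ are bases and $P\subseteq B_2$, there is $D\subseteq B_1$ with $|D|=|P|$ such that $(B_1\setminus D)\cup P$ and $(B_2\setminus P)\cup D$ are both bases.

The set $D$ can be found in polynomial time by matroid partition.

Throughout this section, $\varepsilon\le1/10$ and $\delta=\varepsilon^{12}$. Constants in $O(\cdot)$ are absolute.

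**Lemma 8.** Suppose $r\in R\subseteq V$, $L>0$, and every point is within distance $\delta^2L$ of $R$. Let $T_1,T_2$ be trees containing $R$, with lengths $c_1,c_2$ and $\omega(T_1)<W\le\omega(T_2)$. Define $b$ by $W=(1-b)\omega(T_1)+b\,\omega(T_2)$, and suppose
$$\Lambda:=(1-b)c_1+bc_2\le2L .$$
Then in polynomial time we can find, with high probability, a rooted tree of weight at least $W$ and length at most $\frac87\Lambda+O(\varepsilon)L$.

*Proof.* Make both trees binary by adding copies of points, with weight zero. Let $C$ be their common node set, and put $A=V(T_1)\setminus C$ and $B=V(T_2)\setminus C$. Scale the weights so that $\omega(B)=1$. Then $\omega(A)<1$ and
$$W=\omega(C)+(1-b)\omega(A)+b .$$

**Easy cases.** Suppose $b\le\varepsilon$. By Lemma 2, cut $T_2$ into at most $1+c_2/(\delta L)$ components, each of length less than $2\delta L$. Join each to $R$. These items cost at most $3\delta L$ each, and at most $(1+\delta)c_2+\delta^2L$ in total.

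Add items to $T_1$ in increasing order of cost per unit of $B$-weight, until $B$-weight at least $b$ has been added. The resulting length is at most $c_1+b(1+\delta)c_2+4\delta L\le\Lambda+O(\varepsilon)L$.

If $c_2=0$ or $b>1-2\varepsilon^2$, then $T_2$ suffices. So assume $b>\varepsilon$, $b':=b+2\varepsilon^2\le1$ and $c_2>0$. In particular, $c_2\le2L/\varepsilon$.

**Small pieces.** Apply Lemma 2 three times:

- to $T_1$, with the weights of $A$ and threshold $\delta$;
- to $T_2$, with the weights of $B$ and threshold $\delta$;
- to $T_2$, with its edge lengths and threshold $\delta c_2$.

Let $C'$ be $C$ together with the ends of all edges selected for deletion. Buy a *link* from each new point to $R$. There are at most $6/\delta$ links, of total length at most $6\delta L$.

Split $T_1$ and $T_2$ at their nodes in $C'$ into edge-disjoint *pieces*. In each piece, the nodes outside $C'$ weigh less than $2\delta$. Each piece of $T_2$ is a single edge or has length less than $2\delta c_2$.

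**Witnesses for $T_1$.** We use the random witness tree of [BGRS]. Let $T_1^\circ$ be the subtree spanned by $C'\cap V(T_1)$. Each of its nodes outside $C'$ picks one of its children in $T_1^\circ$, uniformly and independently. Following picks from a node $x$ leads to a node $\bar x\in C'$.

For each unpicked edge $xy$ of $T_1^\circ$, create an abstract *witness* edge $\bar x\bar y$. It is a witness of every edge on the $\bar x$–$\bar y$ path in $T_1$. The witnesses connect $C'\cap V(T_1)$.

Now consider a subtree hanging off $T_1^\circ$ at a node $x$. If $x\notin C'$, its edges inherit the witnesses of the parent edge of $x$. If $x\in C'$, create a new loop at $x$ as their only witness.

Let $j_f\ge1$ be the number of witnesses of an edge $f$. For $f\in T_1^\circ$, walk upwards from its lower end along picked edges. Each node reached that has two children in $T_1^\circ$ contributes one witness, and the first unpicked edge contributes one more. Thus $\Pr[j_f>j]\le2^{-j}$. This bound also holds for edges outside $T_1^\circ$. Hence
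$$\mathbb E[b^{j_f}]\ge\sum_{j\ge1}(b/2)^j=\frac b{2-b}.\tag{12}$$

Assign the weight of each node of $T_1$ outside $C'$ to one witness of its parent edge. Call the total assigned to a witness its *load*. The edges with a given witness lie in one piece, so each load is less than $2\delta$. The total load is at most 1.

**Exchanges.** We use a block version of swap rounding [CVZ]. Represent the $i$-th piece of $T_2$ by an abstract spanning tree $P_i$ on its nodes in $C'$. Maintain an edge set $H$, initially the links, and a set $S$ of undecided witnesses, initially all of them. The invariant before step $i$ is that both $H\cup S$ and $H\cup\bigcup_{j\ge i}P_j$ connect $C'$.

In the graphic matroid with $H$ contracted, choose bases inside $S$ and inside $\bigcup_{j\ge i}P_j$. The exchange theorem gives $D\subseteq S$ with $|D|\le|P_i|$ such that both
$$H\cup P_i\cup(S\setminus D)\qquad\text{and}\qquad H\cup D\cup\bigcup_{j>i}P_j$$
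connect $C'$. Remove $D$ from $S$. Adding either $P_i$ or $D$ to $H$ now preserves the invariant.

Draw an independent uniform number $u_i\in[0,1]$.

- Suppose $D$ has load at most $\sqrt\delta$. If $u_i\le b$, add $P_i$ to $H$ and *drop* all of $D$. Otherwise add $D$ to $H$.
- Suppose $D$ has larger load. Call the step *heavy*. Add $P_i$ to $H$, and drop each member of $D$ independently with probability $b$.

Buy piece $i$ if $u_i\le b'$ or the step is heavy. After the last step, drop each undecided witness independently with probability $b$.

The output consists of the links, the bought pieces, and all edges of $T_1$ that have an undropped witness. It contains a path between the ends of every edge of $H$, so it connects $C'$. Each bought piece and each retained edge is connected to $C'$ in the output. So the output is connected.

**Weight.** Each witness is decided by exactly one coin, which drops it with conditional probability $b$. A coin decides load at most $\sqrt\delta$. The dropped load minus $b$ times the total load is therefore a sum of martingale differences, with variance at most $\sqrt\delta=\varepsilon^6$.

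The weight of $B\setminus C'$ in pieces with $u_i\le b'$ has mean $b'\omega(B\setminus C')$ and variance at most $2\delta\le\varepsilon^6$.

By Chebyshev's inequality, with probability at least $1-2\varepsilon^2$ both quantities deviate from their means by at most $\varepsilon^2$. The output contains all of $C'$, so its weight is then at least
$$\omega(C)+(1-b)\omega(A)+b'-2\varepsilon^2=W .$$

**Length.** There are at most $1/\sqrt\delta$ heavy steps. None involves a single-edge piece, since then $|D|\le1$. So heavy steps cost at most $2\sqrt\delta\,c_2$ in total.

At most $j_f$ coins decide the witnesses of an edge $f$. Given the witness sets, all of them are therefore dropped with probability at least $b^{j_f}$. By (12) and $c_2\le2L/\varepsilon$, the expected length of the output is at most $c_3+O(\varepsilon)L$, where
$$c_3=\frac{2(1-b)}{2-b}\,c_1+bc_2\le2\Lambda .$$

By Markov's inequality, the length is at most $1+\varepsilon$ times this bound with probability at least $\varepsilon/(1+\varepsilon)$. So with probability at least $\varepsilon/2$, a run has weight at least $W$ and length at most $c_3+O(\varepsilon)L$.

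Repeat, and return the shortest feasible tree found, including $T_2$ as a candidate. For $t=(2-b)/(2-b+b^2)\in[0,1]$,
$$\min\{c_2,c_3\}\le tc_3+(1-t)c_2=\frac{2\Lambda}{2-b+b^2}\le\frac87\Lambda .$$
This proves the lemma. ∎

**Proof of Theorem 2.** Scale $\omega$ and $W$ to integers, and let $T^*$ be optimal. The case $\mathrm{OPT}=0$ can be checked directly. Otherwise guess $L\in[\mathrm{OPT},2\,\mathrm{OPT}]$ as in Section 5.

Following [AK], guess a maximal set $R\ni r$ of points of $T^*$ that are pairwise more than $\delta^2L$ apart. By (1), $|R|\le1+2/\delta^2$, so there are polynomially many guesses. Delete all points farther than $\delta^2L$ from $R$. The tree $T^*$ survives.

For $z\ge0$, apply Theorem 1 with prizes $z\omega_v$, increased by $L$ on $R$. Join any missed point of $R$ directly to $r$. This costs at most $L$, so it does not worsen the objective. We obtain a tree $T_z\supseteq R$ with
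$$d(T_z)\le(\tfrac32+\varepsilon)\mathrm{OPT}+z\,(\omega(T_z)-W).\tag{13}$$

If the tree for $z=0$ meets the quota, return it. For $z=3L$, inequality (13) and integrality force $\omega(T_z)\ge W$. Bisection therefore finds $z_1<z_2\le z_1+\varepsilon L/\omega(V)$ with
$$\omega(T_{z_1})<W\le\omega(T_{z_2}).$$
It uses polynomially many calls, all of which succeed with high probability.

Define $b$ and $\Lambda$ for these two trees as in Lemma 8. Averaging (13) with coefficients $1-b$ and $b$ gives
$$\Lambda\le(\tfrac32+\varepsilon)\mathrm{OPT}+\varepsilon L\le2L .$$
Lemma 8 yields a feasible tree of length at most $(\frac{12}7+O(\varepsilon))\,\mathrm{OPT}$. Return the shortest feasible tree over all guesses, and rescale $\varepsilon$.

For $k$-MST, expand the metric edges into paths of $G$, take a spanning tree, and prune non-root leaves until exactly $k$ vertices remain. ∎

## 7. Remarks

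The exponent of the running time grows exponentially in a power of $1/\varepsilon$, and we have not tried to reduce it. The guarantees compare against integral optima, so they give no integrality gap bound for the standard relaxations. We leave open whether the factor $8/7$ can be removed, and whether Theorem 1 holds with the Steiner tree factor $\ln4$ of [BGRS] in place of $3/2$.
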